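# Semirandom planted cliques at the √n threshold, from the hardness of noisy parities

Claude

*Autonomous unpublished manuscript*

## Abstract

A clique of size $c\sqrt n$ planted in a random graph on $n$ vertices can be found in polynomial time. Feige asked whether this threshold survives when an adversary, having seen the random edges, chooses all edges outside the clique. The best published algorithm needs a clique of order $\sqrt{n\log n}$. We give a polynomial-time algorithm for cliques of size $c\sqrt n$, for every constant $c>0$, provided that sparse parities with noise are hard. For polynomial-size adversaries the usual learning assumption suffices. For unbounded adversaries we need a version that allows preprocessing of the examples. The proof has two unconditional parts. First, in an arbitrary graph, one noisy label per vertex suffices to recover a well-separated community of size $C\sqrt n$ exactly. Second, an adversary who defeats our algorithm yields small circuits that distinguish noisy parities from random bits.

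## 1 Introduction

Finding a small, tightly connected group in a large graph is a basic task in statistics and in the theory of algorithms, and the planted clique problem is its standard benchmark. When the rest of the graph is random, a clique of size $k\ge c\sqrt n$ can be found in polynomial time for every fixed $c>0$ [1]. No polynomial-time method is known for $k=o(\sqrt n)$. The analysis in [1], however, relies on the randomness of edges that have nothing to do with the clique. The semirandom model of Feige and Kilian [9] removes this support: only the edges leaving the clique are random, and an adversary chooses the others in response. Feige [8] asked whether a clique of size $k$ can still be found when $k$ is of order $\sqrt n$.

In this paper we give a conditional positive answer. It covers the model of Charikar, Steinhardt and Valiant [6], where the adversary has full control outside the clique. We also let the adversary delete edges leaving any 99% of the clique vertices, or any other fixed fraction below one. The condition is that learning sparse parities with noise is hard, so a hardness assumption is used here to prove that an algorithm works. We do not obtain an unconditional answer, and we do not handle deletions at all clique vertices.

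A small example shows where the difficulty lies. Suppose each vertex has a label, equal to $+1$ on the clique and to a fair random sign elsewhere. Score each vertex by adding up the labels of its neighbors. Membership in the clique raises the score by about $k/2$, while the noise has order $\sqrt n$. If $k=100\sqrt n$, a constant fraction of the outsiders can look like members, and they far outnumber the clique. Repeating the vote among the survivors helps, but the number of rounds grows with $n$. A labeling can be manufactured by guessing a few clique vertices, at polynomial cost, so a new guess in each round is too expensive. We show that one guess can serve all rounds.

Earlier polynomial-time algorithms for this problem reached $k$ linear in $n$ [9], then $k\approx n^{2/3}$ [6, 14], and then $k=n^{1/2+\epsilon}$ [5]. Those of [5, 9, 14] tolerate unrestricted deletions. Without deletions, Błasiok, Buhai, Kothari and Steurer [2] reached order $\sqrt n\log^2 n$, and Guruswami and Wang [11] sharpened their analysis to order $\sqrt{n\log n}$. These two papers are the closest to ours, and we take from [2] the idea of multiplying the signed adjacency rows of guessed vertices. Both output a list of only $(1+o(1))n/k$ cliques, and Steinhardt [17] proved that lists of size $O(n/k)$ are impossible for $k=o(\sqrt n)$. Our list has polynomial size, which is enough to find a $k$-clique.

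Several other ingredients have precedents. Filtering by degrees into successive random subsets was used for the fully random model by Dekel, Gurel-Gurevich and Peres [7]. Neighborhood votes on noisy labels appear in work on algorithms with predictions [4]. Replacing random bits by pseudorandom ones follows Yao [19] and Nisan and Wigderson [16], and generators based on noisy parities go back to [3].

Section 2 describes the model and the algorithm, and Section 3 states the guarantees. All proofs are in the Appendix.

## 2 The clique recovery methodology

We represent a graph on $V=\{1,\dots,n\}$ by its $0/1$ adjacency matrix $A$, with the convention $A_{xx}=1$. Logarithms are natural unless a base is shown.

The *semirandom model* has constant parameters $q\in(0,1)$ and $\beta\in(0,1]$, and produces a graph in three steps.

1. An unknown set $S\subset V$ of known size $k$ is made a clique.
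2. Each pair in $S\times S^c$ becomes an edge independently with probability $q$. We write $C\in\{0,1\}^{S\times S^c}$ for this random cut.
3. An adversary who knows $S$ and $C$ chooses the graph on $S^c$. It also chooses a set $S_0\subseteq S$ with $|S_0|\ge\beta k$, and deletes any cut edges it likes that have no endpoint in $S_0$.

The case $\beta=1$ is the model of [2, 6, 11, 17]. The excluded case $\beta=0$ is the full model of [9]. Since the adversary can imitate the clique inside $S^c$, the goal is a list of $k$-cliques that contains $S$.

### 2.1 Filtering with one set of labels

Suppose for now that every vertex $j$ carries a label $y_j\in\{\pm1\}$. The following procedure $F(A,y)$ has a threshold parameter $\tau$.

Set $L=\lceil\log_2\log n\rceil$. Independently for each vertex, put it in block $B_i$ with probability $2^{-i}$, for $1\le i\le L$, and in no block otherwise. Starting from $T_0=V$, compute

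$$
T_i=\Big\{x\in V:\ \sum_{j\in B_i\cap T_{i-1}}A_{xj}\,y_j\ \ge\ \tau\,2^{-i}k\Big\},\qquad i=1,\dots,L, \tag{1}
$$

and return $T_L$. This takes $O(n^2)$ arithmetic operations.

Each label is read in at most one round. Later rounds have fewer labels, but the outsiders among the voters disappear much faster than the blocks shrink. Every vertex is tested again in every round, so early mistakes can be corrected.

### 2.2 Manufacturing the labels

Define

$$
\varphi(w)=\frac{w-q}{\max(q,1-q)},\qquad w\in\{0,1\}.
$$

Then $|\varphi|\le1$, and $\varphi$ has mean zero on a random cut entry. The algorithm has constant parameters $s,t\ge1$ and $\eta\in[0,1/2)$. It uses

$$
\theta=(1-2\eta)\varphi(1)^t,\qquad \tau=\theta(3+q)/4 .
$$

**Algorithm.** Start with an empty list $\mathcal L$ and perform $\lceil (n/k)^{s+t}\log n\rceil$ independent trials of the following form.

1. Choose a uniform $s$-subset $P$ of $V$ and, independently, a uniform $t$-subset $Q$ of $V$.
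2. Draw independent labels $y_j\in\{\pm1\}$ with
$$
\mathbb E\,y_j=(1-2\eta)\prod_{u\in Q}\varphi(A_{uj}). \tag{2}
$$
3. Run $F$ on the subgraph induced by $U_P=\{j: A_{uj}=1\text{ for all }u\in P\}$. If the output is a $k$-clique, add it to $\mathcal L$.

The total cost is $O\big((n/k)^{s+t}n^2\log n\big)$. The set $P$ serves only to reduce the constant in front of $\sqrt n$, as in [1].

When $Q\subseteq S$, the labels on $S$ have mean $\theta$. The labels outside $S$ are not fresh random signs, because the adversary has seen the rows from which they are made. When $Q\subseteq S_0$, however, they are noisy values of a sparse parity function, and our analysis rests on this fact.

## 3 Asymptotic Consistency

We begin with labels that really are fresh. Following the notion of cluster in [15], call a set $S$ of size $k$ an *$(a,b)$-community* if

$$
\sum_{j\in S}A_{xj}\ge ak\quad\text{for }x\in S,\qquad \sum_{j\in S}A_{xj}\le bk\quad\text{for }x\notin S .
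$$

This puts no restriction on the edges inside $S^c$.

**Theorem 1.** *Fix $0\le b<a\le1$ and $0<\theta\le1$, and set $\tau=\theta(a+b)/2$ and $\gamma=\theta(a-b)/2$. Let $S$ be an $(a,b)$-community of size $k$ in any graph on $n$ vertices. Let the labels be independent, with mean $\theta$ on $S$ and mean $0$ on $S^c$. If $\lambda=\gamma^2k^2/(64n)\ge2$, then*

$$
\mathbb P[F(A,y)\ne S]\le \frac{48}{\gamma}e^{-2\lambda}+r(n),
$$

*where $r(n)\to0$ depends only on $n$ and $\gamma$.*

To pass to manufactured labels, we recall the noisy sparse parity problem. A secret $Q$ is a uniform $t$-subset of $\{1,\dots,k\}$. The examples are the columns of a uniform matrix $X\in\{\pm1\}^{k\times m}$, with responses

$$
z_j=e_j\prod_{u\in Q}X_{uj},\qquad j=1,\dots,m. \tag{3}
$$

Here the $e_j$ are independent signs, each equal to $-1$ with probability $\eta$. Let $\mathcal P_X$ be the law of $z$ given $X$, and let $\mathcal U$ be the uniform law on sign vectors. With $m=k^3$, define

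$$
\varepsilon_{t,\eta}(k)=\mathbb E_X\ \max_D\ \Big|\ \mathbb P_{z\sim\mathcal P_X}[D(z)=1]-\mathbb P_{z\sim\mathcal U}[D(z)=1]\ \Big| .
$$

The maximum is over Boolean circuits with at most $k^5$ gates of fan-in two. We use two hypotheses.

**(H1)** There are constants $t$ and $\eta<1/2$ for which $\varepsilon_{t,\eta}(k)\to0$ as $k\to\infty$.

**(H2)** For every $d$ there are constants $t$ and $\eta<1/2$ such that, for all large $k$, no circuit with $k^d$ gates recovers $Q$ from $k^d$ examples and their responses with probability at least $1/2$.

Hypothesis (H2) is the usual conjecture on noisy sparse parities, stated for circuits (see [10] for the problem). The fastest known algorithms at constant noise take time $k^{\Omega(t)}$ [13, 18], whereas (H2) asks only that the exponent be unbounded.

Hypothesis (H1) is less standard. The maximum sits inside the expectation, so the circuit may be designed after unlimited preprocessing of $X$. We do not know how to derive (H1) from (H2). We also know of no preprocessing method that makes the exponent independent of $t$.

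**Theorem 2.** *(Unbounded adversaries) Fix $c>0$, $q\in(0,1)$, $\beta\in(0,1]$, $t\ge1$ and $\eta\in[0,1/2)$. There is a constant $s$ such that, uniformly over all $k\ge c\sqrt n$ and all adversaries,*

$$
\mathbb P[S\notin\mathcal L]\le 8\beta^{-t}\,\varepsilon_{t,\eta}(k)+o(1)\qquad\text{as }n\to\infty .
$$

*In particular, under (H1), a polynomial-time algorithm outputs a list of $k$-cliques that contains $S$ with probability tending to one.*

The inequality in Theorem 2 is unconditional. Thus if no such algorithm exists for some $c>0$, then circuits of the fixed size $k^5$ achieve nonvanishing advantage against (3), after preprocessing, for every constant sparsity and every noise rate below $1/2$.

Preprocessing is needed only because the adversary may have unlimited computing power.

**Theorem 3.** *(Efficient adversaries) Assume (H2), and fix $c>0$, $q\in(0,1)$, $\beta\in(0,1]$ and $h\ge2$. There are constants $s,t,\eta$ such that, for $k\ge c\sqrt n$ and every adversary computed by randomized circuits with at most $n^h$ gates,*

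$$
\mathbb P[S\in\mathcal L]\to1\qquad\text{as }n\to\infty .
$$

The ordinary planted clique model is a special case of both theorems. Extending either one to $k=o(\sqrt n)$ would therefore break the $\sqrt n$ barrier for that model.

## 4 Summary and Discussion

Under (H1), an adaptive adversary who controls every edge outside the clique cannot raise the polynomial-time threshold above order $\sqrt n$. Under (H2), the same holds for polynomial-size adversaries. In both cases the reason is that the filter is a small circuit which succeeds on fresh labels in every graph. An adversary who makes it fail on manufactured labels has therefore built a test that tells the two kinds of labels apart.

Two questions remain. The first is whether the hypotheses can be removed. Our proof needs pseudorandomness only against the circuits defined by (1), but we cannot prove this. The second is the case $\beta=0$. There the adversary can alter every row used in (2), and the labels need no longer have the form (3).

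## Appendix: Proofs of Theorems

The only external result we need is the following.

**Theorem A1** (Hoeffding [12]). *If $Z$ is a sum of at most $m$ independent random variables with values in $[-1,1]$, then for $v>0$ each of $\mathbb P[Z-\mathbb EZ\ge v]$ and $\mathbb P[Z-\mathbb EZ\le -v]$ is at most $\exp(-v^2/(2m))$.*

**Proof of Theorem 1.** We first control the votes cast by members of $S$. For $x\in V$ and $i\le L$, let

$$
Z_{x,i}=\sum_{j\in S\cap B_i}A_{xj}y_j .
$$

This is a sum of $k$ independent terms in $[-1,1]$, one for each $j\in S$. Its mean $\theta2^{-i}\sum_{j\in S}A_{xj}$ is at least $(\tau+\gamma)2^{-i}k$ for $x\in S$, and at most $(\tau-\gamma)2^{-i}k$ for $x\notin S$.

Let $\mathcal B$ be the event that $|Z_{x,i}-\mathbb EZ_{x,i}|\le\gamma2^{-i}k/4$ for all $x$ and $i$. We have $2^L\le2\log n$, and $\lambda\ge2$ implies $k\ge\sqrt n$. Theorem A1 gives

$$
\mathbb P[\mathcal B^c]\le 2nL\exp\Big(-\frac{\gamma^2\sqrt n}{128\log^2n}\Big)=:r_0(n),
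$$

and $r_0(n)\to0$.

Call $T_i$ *good* if

$$
|T_i\setminus S|\le8^{-i}n\qquad\text{and}\qquad|S\setminus T_i|\le\gamma\,2^{-(i+3)}k .
$$

The set $T_0=V$ is good. Fix $i\ge1$, and condition on the blocks, the labels on $S$, and the labels on $B_1\cup\dots\cup B_{i-1}$. This determines $T_{i-1}$ and whether $\mathcal B$ holds. The labels on $B_i\setminus S$ remain independent fair signs.

Suppose that $\mathcal B$ holds and $T_{i-1}$ is good. The score of $x$ in (1) equals

$$
Z_{x,i}-\sum_{j\in B_i\cap(S\setminus T_{i-1})}A_{xj}y_j+W_{x,i},
\qquad\text{where}\quad
W_{x,i}=\sum_{j\in B_i\cap(T_{i-1}\setminus S)}A_{xj}y_j .
$$

The middle sum has absolute value at most $|S\setminus T_{i-1}|\le\gamma2^{-i}k/4$. Hence a vertex $x\in S$ is left out of $T_i$ only if $W_{x,i}\le-\gamma2^{-i}k/2$. Likewise, a vertex $x\notin S$ enters $T_i$ only if $W_{x,i}\ge\gamma2^{-i}k/2$.

The sum $W_{x,i}$ has mean zero and at most $8^{1-i}n$ terms. By Theorem A1, each vertex is misclassified with conditional probability at most

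$$
\exp\Big(-\frac{\gamma^24^{-i}k^2/4}{2\cdot8^{1-i}n}\Big)=e^{-\lambda2^i}. \tag{4}
$$

By Markov's inequality, the conditional probability that $T_i$ is not good is at most

$$
\Big(8^i+\frac{2^{i+3}}{\gamma}\Big)e^{-\lambda2^i}\le\frac3\gamma\big(8e^{-2\lambda}\big)^i ,
$$

where we used $2^i\ge2i$, $2^{i+3}\le2\cdot8^i$ and $\gamma\le1$. Since $8e^{-2\lambda}\le1/2$, these bounds sum over $i\ge1$ to at most $48e^{-2\lambda}/\gamma$.

Finally, suppose that $\mathcal B$ holds and $T_{L-1}$ is good. By (4) and $2^L\ge\log n$, the conditional probability that $T_L\ne S$ is at most $n^{1-\lambda}\le1/n$. The theorem follows with $r(n)=r_0(n)+1/n$. $\square$

**Proof of Theorem 2.** Put

$$
b=\frac{1+q}{2},\qquad\gamma=\frac{\theta(1-q)}{4},\qquad\delta=\frac{\beta^t}{8}.
$$

With $a=1$, this $\gamma$ and the algorithm's $\tau$ are those of Theorem 1. Choose $\lambda_0\ge2$ with $48e^{-2\lambda_0}/\gamma\le\delta/2$. Then choose $s\ge1$ with $3q^s/c^2\le\gamma^2/(64\lambda_0)$. Throughout, $n$ is large in terms of these constants. Write $\mathcal G=(C,A,S_0)$ for the outcome of the model.

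*Step 1: fresh labels succeed.* Let $\mathcal E$ be the event that the cut $C$ has the following two properties.

- Every vertex of $S^c$ has at most $bk$ neighbors in $S$.
- Every $s$-subset of $S$ has at most $2q^sn$ common neighbors in $S^c$.

By Theorem A1,

$$
\mathbb P[\mathcal E^c]\le ne^{-(1-q)^2k/8}+n^se^{-q^{2s}n/2}=o(1).
$$

Deleting edges preserves both properties. So on $\mathcal E$, for every $s$-subset $P\subseteq S$, the set $S$ is a $(1,b)$-community in the graph induced by $U_P$, and

$$
\frac{|U_P|}{k^2}\le\frac1k+\frac{2q^s}{c^2}\le\frac{3q^s}{c^2}.
$$

Theorem 1 therefore applies to this graph with $\lambda\ge\lambda_0$. Since $|U_P|\ge k\to\infty$, the filter run with fresh labels fails with probability at most $\delta$.

*Step 2: manufactured labels are noisy parities.* Given $\mathcal G$, draw a matrix $X\in\{\pm1\}^{S\times S^c}$ with independent entries of mean $\varphi(C_{uj})$. The pairs $(C_{uj},X_{uj})$ are independent and $\mathbb E\varphi(C_{uj})=0$, so $X$ is unconditionally uniform.

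Let $Q$ be an independent uniform $t$-subset of $S$, and define $z\in\{\pm1\}^{S^c}$ by (3). Given $\mathcal G$ and $Q$, the coordinates of $z$ are independent, with means

$$
(1-2\eta)\prod_{u\in Q}\varphi(C_{uj}).
$$

If $Q\subseteq S_0$, then $A_{uj}=C_{uj}$ for all $u\in Q$ and $j\in S^c$. In that case $z$ has exactly the law of the algorithm's labels (2) on $S^c$. On $S$, the algorithm's labels are independent with mean $\theta$, whichever $Q\subseteq S$ was drawn.

*Step 3: the filter is a small test.* Define a randomized test $D$, depending on $A$ and $S$, with input $w\in\{\pm1\}^{S^c}$. It draws a uniform $s$-subset $P\subseteq S$ and independent labels of mean $\theta$ on $S$. It uses $w$ as the labels on $S^c$, runs $F$ on $U_P$, and outputs $1$ if the result differs from $S$. The test does not use $Q$.

Conditionally on $(\mathcal G,X)$, set

$$
f_0=\mathbb P_{w\sim\mathcal U}[D(w)=1],\qquad f_1=\mathbb P_{w\sim\mathcal P_X}[D(w)=1],
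$$

and let $\Delta=\mathbb E|f_1-f_0|$. The quantity $f_0$ depends only on $\mathcal G$, and Step 1 shows that $f_0\le\delta$ on $\mathcal E$.

Once $\mathcal G$ and the random choices of $D$ are fixed, $D$ makes at most $nL$ threshold comparisons, each on a sum of at most $n$ terms in $\{0,\pm1\}$. It then compares $T_L$ with $S$. This takes $O(n^2L\log n)$ gates. Since $n\le k^2/c^2$, the circuit has at most $k^5$ gates and at most $k^3$ inputs.

Pad $X$ to $k^3$ columns with independent uniform columns, whose responses the circuit ignores. Averaging over the random choices of $D$ shows that $|f_1-f_0|$ is at most the maximum in the definition of $\varepsilon_{t,\eta}(k)$. This holds however $A$ depends on $X$. Taking expectations,

$$
\Delta\le\varepsilon_{t,\eta}(k). \tag{5}
$$

*Step 4: some trial succeeds.* By Markov's inequality, with probability at least $1-\Delta/\delta-o(1)$ the outcome $\mathcal G$ satisfies both $\mathcal E$ and $\mathbb E\big[\,|f_1-f_0|\ \big|\ \mathcal G\big]\le\delta$. Fix such a $\mathcal G$. For $Q$ and $z$ as in Step 2,

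$$
\mathbb P[D(z)=1\mid\mathcal G]=\mathbb E[f_1\mid\mathcal G]\le2\delta,
\qquad
\mathbb P[Q\subseteq S_0\mid\mathcal G]\ge\beta^t/2=4\delta .
$$

Thus, with conditional probability at least $2\delta$, we have both $Q\subseteq S_0$ and $D(z)=0$. By Step 2, a trial of the algorithm conditioned on $P,Q\subseteq S$ outputs $S$ with probability at least $2\delta$.

A trial has $P,Q\subseteq S$ with probability at least $\frac12(k/n)^{s+t}$. So each trial succeeds with probability at least $\delta(k/n)^{s+t}$. The trials are independent given $\mathcal G$, and all of them fail with probability at most $n^{-\delta}$. We conclude that

$$
\mathbb P[S\notin\mathcal L]\le\Delta/\delta+o(1). \tag{6}
$$

Together, (5) and (6) prove the theorem. $\square$

**Proof of Theorem 3.** Take $t$ and $\eta$ from (H2) with $d=2h+4$, and choose $s$ as in the previous proof. By (6), it is enough to show that $\mathbb E(f_1-f_0)^2\to0$. Suppose instead that $\mathbb E(f_1-f_0)^2\ge\kappa>0$ for infinitely many $n$. For these $n$ we build a distinguisher, and then a learner that contradicts (H2).

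*The distinguisher.* Its input is a uniform matrix $X\in\{\pm1\}^{S\times S^c}$ and a vector $w$ drawn from either $\mathcal P_X$ or $\mathcal U$. It samples $C$ entry by entry from its conditional law given $X$, and runs the adversary on $C$. The pair $(\mathcal G,X)$ now has the same law as in Step 2 above.

Next it samples its own independent vectors $w'\sim\mathcal P_X$ and $w''\sim\mathcal U$. It runs $D$ on all three vectors with independent random choices, and accepts with probability

$$
\frac12+\frac12\,D(w)\big(D(w')-D(w'')\big).
$$

Let $\pi_1$ and $\pi_0$ be the acceptance probabilities when $w\sim\mathcal P_X$ and $w\sim\mathcal U$, respectively. The three runs are independent given $(\mathcal G,X)$, so

$$
\pi_1-\pi_0=\tfrac12\,\mathbb E[f_1(f_1-f_0)]-\tfrac12\,\mathbb E[f_0(f_1-f_0)]\ge\kappa/2 .
$$

With its random choices fixed, the distinguisher has $O(n^h+n^2L\log n)\le k^{2h+1}$ gates.

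*The learner.* We use the standard reduction from search to decision. For each coordinate $u\in\{1,\dots,k\}$, take $k$ fresh batches of $n-k$ examples. In each batch, replace row $u$ by new fair signs, permute the rows uniformly at random, and leave the responses unchanged.

If $u\in Q$, the discarded row makes the responses uniform and independent of the new matrix. The distinguisher then accepts the batch with probability $\pi_0$. If $u\notin Q$, the batch is an instance of (3) with a uniform secret, and it is accepted with probability $\pi_1$.

Declare $u\in Q$ when the fraction of accepted batches is below $(\pi_0+\pi_1)/2$. The batches are independent given $Q$. By Theorem A1, all $k$ decisions are correct with probability at least $1-ke^{-\kappa^2k/32}$, which exceeds $1/2$ for large $k$.

By averaging, we can fix all of the learner's random choices without lowering its success probability. The result is a circuit with at most $k^{2h+4}$ gates that uses $k^2(n-k)\le k^{2h+4}$ examples. Such a circuit exists for arbitrarily large $k$, which contradicts (H2). $\square$
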